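# High-dimensional Berry–Esseen bound for polynomially mixing random samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Berry–Esseen bound of order $(\log p)^{3/2}/\sqrt n$ over hyper-rectangles for sums of $n$ stationary random vectors in $\mathbb R^p$ whose $\beta$-mixing coefficients are $O(k^{-a})$ for some $a>2$. We assume only a nondegenerate long-run covariance and a third-moment condition, and $\log p$ may grow like a small power of $n$. This is the optimal rate for independent samples, with no factor of $\log n$. It fails for $a<2$. In contrast with the independent case, even the power $n^{-1/2}$ fails for every $a$ if nondegeneracy is dropped. The proof first gives a Gaussian approximation at a mesoscopic scale, and then reaches unit scale by averaging over shifts of the sampling window.

**Keywords:** High-dimensional inference; Berry–Esseen bound; absolute regularity; anti-concentration.

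## 1. Introduction

Simultaneous inference for a large panel of time series rests on a Gaussian approximation to a sum of dependent random vectors. In practice the dependence seldom has a finite range or a known parametric form. Mixing conditions require neither, so it is natural to ask how accurate the approximation is under mixing alone.

We measure accuracy by
$$
\mu(U,V):=\sup_R\,\bigl|\mathbb P[U\in R]-\mathbb P[V\in R]\bigr|,
$$
where $R$ ranges over all hyper-rectangles in $\mathbb R^p$. For independent samples, the theory begun by Chernozhukov, Chetverikov and Kato (2013) is nearly complete. Under a nondegenerate covariance, Kuchibhotla and Rinaldo (2020), Lopes (2022) and Chernozhukov, Chetverikov and Koike (2023) reached $n^{-1/2}$ up to logarithms. Aronow and Lopatto (2026) obtained $(\log p)^{3/2}/\sqrt n$ for bounded summands, matching the lower bound of Fang and Koike (2021). Chernozhukov, Chetverikov, Kato and Koike (2026) and Lopes and Masini (2026) removed nondegeneracy at the cost of logarithmic factors.

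For dependent samples, Bong, Kuchibhotla and Rinaldo (2022, 2023) reached $n^{-1/2}$ up to logarithms under $m$-dependence, and pointed to dependence of unbounded range as a next step. The published bounds under mixing are much slower. Chernozhukov, Chetverikov and Kato (2019) treat $\beta$-mixing by blocking, and Chang, Chen and Wu (2024) obtain $n^{-1/9}$ under geometric strong mixing. Under polynomial mixing the blocks must have polynomial length, so blocking loses a power of $n$. Even for $p=1$, the classical $n^{-1/2}$ bounds use further structure: the Markov property (Bolthausen, 1982), uniform mixing (Rio, 1996), or a Bernoulli shift representation (Jirak, 2016). For general exponentially mixing sequences, Tikhomirov (1980) gives $n^{-1/2}(\log n)^2$.

We show that stationary samples with $\beta(k)=O(k^{-a})$, $a>2$, attain the optimal rate for independent samples in both $n$ and $p$. No representation of the process is assumed. We also show that the threshold $2$ is sharp and that the covariance condition cannot be dropped.

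## 2. Summation of $\beta$-mixing random vectors

Let $(X_i)_{i\in\mathbb Z}$ be a strictly stationary sequence of centered random vectors in $\mathbb R^p$. We write $x^{(k)}$ for the $k$-th coordinate of $x$, and $\|x\|=\max_k|x^{(k)}|$. Put
$$
S_{(i,j]}:=X_{i+1}+\dots+X_j,\qquad S_n:=S_{(0,n]},\qquad \Sigma:=\sum_{l\in\mathbb Z}\mathbb E[X_0X_l^\top],
$$
and let $Y_n\sim N(0,n\Sigma)$.

For $k\ge1$, $\beta(k)$ is the total variation distance between the joint law of $\big((X_i)_{i\le0},(X_i)_{i\ge k}\big)$ and the product of its two marginals. We set $\beta(0)=1$. Let $Q(u):=\inf\{x\ge0:\mathbb P[\|X_0\|>x]\le u\}$.

**Notation.** We write $\ell:=\log(ep)$. The vector $Z$ is standard Gaussian and independent of everything else, and $\mathbf 1=(1,\dots,1)$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on the numbers $a,b$ in (MIX) below. For smooth $g$,
$$
|g|_0:=\sup_x|g(x)|,\qquad |g|_m:=\sup_x\sum_{k_1,\dots,k_m}|\partial_{k_1}\cdots\partial_{k_m}g(x)|.
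$$
For $R=\prod_k[u_k,v_k]$, let
$$
f_{R,s}(x):=\mathbb P[x+sZ\in R],\qquad d_k(x):=\max\{x^{(k)}-v_k,\ u_k-x^{(k)}\}.
$$
The two largest of $d_1,\dots,d_p$ are denoted by $d_{(1)}\ge d_{(2)}$, with $d_{(2)}=-\infty$ if $p=1$.

## 3. High-dimensional Berry–Esseen bound for $\beta$-mixing samples with nondegenerate long-run covariance

For some $a>2$ and $b,\underline\sigma>0$, we assume
$$
\beta(k)\le b\,k^{-a}\quad(k\ge1), \tag{MIX}
$$
$$
\lambda_{\min}(\Sigma)\ge\underline\sigma^2, \tag{MIN-EV}
$$
$$
\nu:=\sum_{k\ge0}(k+1)\,\theta(k)<\infty,\quad\text{where}\quad \theta(k):=\int_0^{\beta(k)}\big(1+Q(u)/\underline\sigma\big)^3\,du. \tag{MOM}
$$
Condition (MOM) is modelled on the quantile condition of Dedecker and Rio (2008). It makes the series defining $\Sigma$ converge absolutely. For $m$-dependent sequences it says only that $\mathbb E\|X_0\|^3<\infty$.

**Theorem 3.1.** *Suppose that (MIX), (MIN-EV) and (MOM) hold, and let $c=(\min\{a,3\}-2)/3000$. If $\nu\log(ep)\le n^c$, then*
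$$
\mu(S_n,Y_n)\le C\,\nu\,\frac{(\log(ep))^{3/2}}{\sqrt n},
$$
*where $C$ depends only on $a$ and $b$.*

Since $\mu\le1$, it follows that $\mu(S_n,Y_n)\le C(\nu\log(ep))^{1/(2c)}/\sqrt n$ for all $n$ and $p$.

For $m=1$, the bound of Bong et al. (2022) has $\log(en)(\log(ep))^2\sqrt{\log(epn)}$ in place of $(\log(ep))^{3/2}$, although it does not require stationarity.

**Corollary 3.2.** *Suppose that (MIX) and (MIN-EV) hold, and that $\|X_0\|$ has $L^q$ norm at most $B$, where $3<q\le\infty$ and $a(1-3/q)>2$. If $(1+B/\underline\sigma)^3\log(ep)\le n^{c/2}$, then*
$$
\mu(S_n,Y_n)\le C(a,b,q)\,(1+B/\underline\sigma)^3\,\frac{(\log(ep))^{3/2}}{\sqrt n}.
$$
*Here and in Theorem 3.1, $Y_n$ may be replaced by $N(0,\operatorname{Var}S_n)$.*

The rate cannot be improved, even for bounded independent samples with independent skewed coordinates (Fang and Koike, 2021, Proposition 1.1). The next result concerns the assumptions.

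**Proposition 3.3.** *For all large $n$ there are stationary sequences with $\beta(k)\le3k^{-a}$, and with each moment of $\|X_0\|$ bounded uniformly in $n$, such that the following hold for some $c'=c'(a)>0$.*

1. *If $1<a<2$, then $p=1$, $\Sigma\ge1$ and $\mu(S_n,Y_n)\ge c'n^{-(a-1)/2}$.*
2. *If $a>2$, then $p=2$, $\Sigma_{11},\Sigma_{22}\ge1$ and $\mu(S_n,Y_n)\ge c'n^{-1/2+1/(a+1)}$.*

Thus the recent near-$n^{-1/2}$ bounds for unrestricted covariance do not extend to any polynomial mixing rate.

## 4. Sketch of Proof

We use two known Gaussian estimates.

**Lemma 4.1.** *Let $R$ be a hyper-rectangle.*

1. *(Anderson, Hall and Titterington, 1998; Fang and Koike, 2021.) For $m\ge0$ and $s>0$, we have $|f_{R,s}|_m\le c_m(\sqrt\ell/s)^m$, where $c_m$ depends only on $m$.*
2. *(Nazarov, 2003; Chernozhukov, Chetverikov and Kato, 2017.) If $G$ is Gaussian and all its coordinates have variance at least $\sigma^2$, then $\mathbb P[|d_{(1)}(G)|\le y]\le Cy\sqrt\ell/\sigma$ for $y>0$, with $C$ absolute.*

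Bong et al. (2022) couple the Berry–Esseen bound to an anti-concentration inequality that holds conditionally on neighbouring observations. Under mixing, that approach meets an obstacle. Decoupling across a gap of length $k$ fails with probability $\beta(k)$. The failure may happen exactly when the sum is near the boundary of $R$, an event whose own probability is only about $n^{-1/2}$. We therefore proceed in two stages. Logarithms and arbitrarily small powers of $n$ are ignored in this section.

The first stage treats the smoothed indicator $f_{R,s}$. This function hardly notices the deletion of a block shorter than $s^2$. Combining block deletion in the manner of Tikhomirov (1980) with the Lindeberg method of Rio (1997), and iterating over the order of the derivatives, we obtain
$$
|\mathbb Ef_{R,s}(S_n)-\mathbb Ef_{R,s}(Y_n)|\lesssim n^{-1/2}+s^{-2a}.
$$

The second stage removes the smoothing. By stationarity, $S_n$ may be replaced by $S_{(h,h+n]}$ with $h$ uniform on $\{1,\dots,A\}$, as in van der Corput's method. As $h$ varies, this sum moves like a random walk. Its occupation measure is singular in high dimension, but its one-dimensional marginals are smooth. By nondegeneracy, only one coordinate is usually near the boundary, so this is enough. The cost of removing the smoothing is
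$$
n^{-1/2}+s^{-2a}+\frac{s^{3/2}}{A^{1/4}\sqrt n}+\frac{s\sqrt A}{n}.
$$
The third term comes from the faces of $R$, and the fourth from its corners.

With $A=n^{3/4}$, all terms are $O(n^{-1/2})$ when $n^{1/(4a)}\ll s\ll n^{1/8}$. Such an $s$ exists exactly when $a>2$. The two stages are stated in full as Lemmas A.1 and A.2.

## 5. Discussion

Theorem 3.1 shows that polynomial $\beta$-mixing with any exponent above $2$ leaves the rate of Gaussian approximation over hyper-rectangles unchanged. If $X_i$ is a vector of $p$ functions of one underlying $\beta$-mixing process, the constants in (MIX) do not depend on $p$. The theorem therefore applies to large families of sample moments, including those of polynomially ergodic Markov chains.

We have not optimized $c$, and the largest admissible growth of $\log p$ remains to be determined. The endpoint $a=2$ is not covered. The proof decouples in total variation, so it does not cover $\alpha$-mixing. Estimation of $\Sigma$ is also left aside.

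## References

- Anderson, N. H., Hall, P. and Titterington, D. M. (1998). Edgeworth expansions in very-high-dimensional problems. *J. Statist. Plann. Inference* 70.
- Aronow, P. M. and Lopatto, P. (2026). Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
- Bolthausen, E. (1982). The Berry–Esseen theorem for strongly mixing Harris recurrent Markov chains. *Z. Wahrsch. Verw. Gebiete* 60.
- Bong, H., Kuchibhotla, A. K. and Rinaldo, A. (2022). High-dimensional Berry–Esseen bound for $m$-dependent random samples. arXiv preprint.
- Bong, H., Kuchibhotla, A. K. and Rinaldo, A. (2023). Dual induction CLT for high-dimensional $m$-dependent data. arXiv:2306.14299.
- Chang, J., Chen, X. and Wu, M. (2024). Central limit theorems for high dimensional dependent data. *Bernoulli* 30.
- Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* 41.
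- Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Detailed proof of Nazarov's inequality. arXiv:1711.10696.
- Chernozhukov, V., Chetverikov, D. and Kato, K. (2019). Inference on causal and structural parameters using many moment inequalities. *Rev. Econ. Stud.* 86.
- Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
- Chernozhukov, V., Chetverikov, D. and Koike, Y. (2023). Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33.
- Dedecker, J. and Rio, E. (2008). On mean central limit theorems for stationary sequences. *Ann. Inst. H. Poincaré Probab. Statist.* 44.
- Fang, X. and Koike, Y. (2021). High-dimensional central limit theorems by Stein's method. *Ann. Appl. Probab.* 31.
- Jirak, M. (2016). Berry–Esseen theorems under weak dependence. *Ann. Probab.* 44.
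- Kuchibhotla, A. K. and Rinaldo, A. (2020). High-dimensional CLT for sums of non-degenerate random vectors: $n^{-1/2}$-rate. arXiv:2009.13673.
- Lopes, M. E. (2022). Central limit theorem and bootstrap approximation in high dimensions: near $1/\sqrt n$ rates via implicit smoothing. *Ann. Statist.* 50.
- Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
- Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. *Lecture Notes in Math.* 1807.
- Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22.
- Rio, E. (1996). Sur le théorème de Berry–Esseen pour les suites faiblement dépendantes. *Probab. Theory Related Fields* 104.
- Rio, E. (1997). About the Lindeberg method for strongly mixing sequences. *ESAIM Probab. Stat.* 1.
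- Tikhomirov, A. N. (1980). On the rate of convergence in the central limit theorem for weakly dependent random variables. *Teor. Veroyatnost. i Primenen.* 25.

## Appendix A. Proofs

### A.1. Detailed proof of Theorem 3.1

We rescale so that $\underline\sigma=1$, and assume without loss of generality that $a\le3$. Since $\nu\ge1$, we may also assume that $n$ exceeds any threshold depending only on $a,b$. Set
$$
\gamma=\frac{a-2}{100},\qquad r=\lceil4/\gamma\rceil,\qquad s_*=n^{1/8-\gamma},\qquad \Delta=\frac{\nu\ell^{3/2}}{\sqrt n}.
$$
Then $c=\gamma/30$ and $s_*\ge n^{0.115}$. Since $a(1/4-3\gamma)\ge1/2+16\gamma$,
$$
\beta(K)\le b\,n^{-1/2-16\gamma}\quad\text{for all }K\ge s_*^2n^{-\gamma}. \tag{1}
$$

Define $P_jg(x)=\mathbb Eg(x+S_j)$ and $\Gamma_jg(x)=\mathbb Eg(x+Y_j)$. Let $\Pi$ denote convolution with an unspecified probability measure. These operators commute and do not increase any $|\cdot|_m$. Since $\Sigma\succeq I$,
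$$
\Gamma_jf_{R,s}=\Pi f_{R,\sqrt{j+s^2}}\qquad(s\ge0). \tag{2}
$$

Fix a symmetric real random variable $\zeta$ with a Schwartz density whose characteristic function $\chi$ vanishes outside $[-1,1]$. For $t_0>0$, put $g_R(x)=\mathbb P[x+t_0^{-1}\zeta\mathbf 1\in R]$. The following two lemmas hold under the hypotheses of the theorem.

**Lemma A.1.** *For every hyper-rectangle $R$ and $n/2\le j\le n$, we have $|(P_j-\Gamma_j)f_{R,s_*}|_0\le C\Delta$.*

**Lemma A.2.** *There is $c_0=c_0(a,b)\in(0,1]$ such that, with $t_0=c_0/\nu$, every bounded hyper-rectangle $R$ satisfies $|\mathbb Eg_R(S_n)-\mathbb Ef_{R,s_*}(S_n)|\le C\Delta$.*

By (2) and Lemma 4.1, $|\Gamma_n1_R|_2\le C\ell/n$. Taylor's formula and the heat equation then show that $\mathbb Eg_R(Y_n)$ and $\mathbb Ef_{R,s_*}(Y_n)$ are both within $C(t_0^{-2}+s_*^2)\ell/n\le C\Delta$ of $\mathbb P[Y_n\in R]$. With the two lemmas, this gives
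$$
|\mathbb Eg_R(S_n)-\mathbb Eg_R(Y_n)|\le C\Delta. \tag{3}
$$

We finish with Esseen's smoothing argument. Let $e(R)=\mathbb P[S_n\in R]-\mathbb P[Y_n\in R]$ and $\mu=\sup_R|e(R)|$. It suffices to consider closed bounded $R$. Choose $y_0=C/t_0$ with $\mathbb P[|\zeta|>t_0y_0]\le1/4$.

Suppose $e(R)\ge0$, and form $R'$ by moving every face of $R$ outward by $y_0$. For $|z|\le y_0$, Lemma 4.1 gives $e(R'-z\mathbf 1)\ge e(R)-Cy_0\sqrt{\ell/n}$. Hence, by (3),
$$
C\Delta\ge\mathbb E\,e(R'-t_0^{-1}\zeta\mathbf 1)\ge\tfrac34|e(R)|-\tfrac14\mu-C\nu\sqrt{\ell/n}.
$$
If $e(R)<0$, move the faces inward, allowing $R'=\emptyset$, and reverse the signs. Taking the supremum over $R$ gives $\mu\le C\Delta$. ∎

### A.2. Proof of Corollary 3.2

Hölder's inequality gives $\theta(k)\le(1+B/\underline\sigma)^3\beta(k)^{1-3/q}$. Thus $\nu\le C(a,b,q)(1+B/\underline\sigma)^3$. Theorem 3.1 applies for large $n$, and the bound is trivial for the remaining $n$.

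For the last assertion, take $\underline\sigma=1$. By the decoupling inequality at the start of Section A.4, the entries of $\operatorname{Var}S_n-n\Sigma$ are at most $4\nu$ in absolute value. Let $G_u\sim N(0,(1-u)n\Sigma+u\operatorname{Var}S_n)$. Gaussian interpolation and Lemma 4.1 give
$$
\Big|\frac d{du}\mathbb Ef_{R,1/n}(G_u)\Big|\le\frac{C\nu\ell}{(1-u)n+n^{-2}}.
$$
The integral over $[0,1]$ is at most $C\nu\ell\log(en)/n$.

Let $R^\pm$ be $R$ with its faces moved outward or inward by $n^{-1/2}$. Up to $O(1/n)$, the indicator $1_R$ lies between $f_{R^-,1/n}$ and $f_{R^+,1/n}$. Applying Lemma 4.1 to $Y_n$ now gives $\mu(G_1,Y_n)\le C\Delta$. ∎

### A.3. Proof of Proposition 3.3

Let $\epsilon_i$ be i.i.d. $N(0,1)$. Independently, let $\eta_i$ be i.i.d., equal to $\pm1$ with probability $\varrho/2$ each and to $0$ otherwise, where $\varrho\le m^{-a-1}$. Put $V_i=\eta_i+\dots+\eta_{i-m+1}$ and $U=V_1+\dots+V_n$.

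The past and future of $(V_i)$ at lag $k$ share fewer than $m$ of the $\eta_i$, and share none if $k\ge m$. Setting the shared variables to zero changes the joint law and each marginal by at most $m\varrho$. Thus $\beta(k)\le3k^{-a}$. All moments of $V_i$ are bounded because $m\varrho\le1$. The long-run variance of $(V_i)$ is $\tau^2:=m^2\varrho$.

*Part 1.* Take $X_i=\epsilon_i+V_i$, $m=\lceil\sqrt n\rceil$ and $\varrho=m^{-a-1}$. Then $\tau^2\asymp n\varrho\asymp n^{-(a-1)/2}$. The function $g(x)=e^{-x^2/(2n)}$ is a mixture of indicators of intervals, so
$$
\sqrt2\,\mu(S_n,Y_n)\ge\sqrt2\,\big(\mathbb Eg(S_n)-\mathbb Eg(Y_n)\big)=\mathbb Ee^{-U^2/(4n)}-(1+\tau^2/2)^{-1/2}.
$$
We have $\mathbb EU^2\le n\tau^2$. Considering a single nonzero $\eta_i$ gives $\mathbb P[|U|\ge m]\ge(n-m+1)\varrho(1-\varrho)^{n+m}\gtrsim\tau^2$. The function $e^{-x}-1+x$ is nonnegative and increasing on $[0,\infty)$, so the first term on the right is at least $1-\tau^2/4+c''\tau^2$ for some $c''>0$. The second term is $1-\tau^2/4+O(\tau^4)$.

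*Part 2.* Take $X_i=(\epsilon_i,\epsilon_i+V_i)$, $m=\lfloor n^{1/(a+1)}\rfloor$ and $\varrho=1/(16n)$. Then $\mathbb EU^+\le m/32$ and $\tau=m/(4\sqrt n)$. For $R=(-\infty,0]^2$,
$$
\mathbb P[S_n\in R]=\mathbb E\Phi(-U^+/\sqrt n)\ge\frac12-\frac m{80\sqrt n},\qquad
\mathbb P[Y_n\in R]=\frac12-\frac{\arctan\tau}{2\pi}\le\frac12-\frac m{32\sqrt n}.
$$
The difference is at least $m/(60\sqrt n)$. ∎

### A.4. Proof of Lemma A.1

To *decouple* across a gap $k$ is to replace the joint law of a past and a future at distance $k$ by the product law. This changes $\mathbb EH$ by at most $2\beta(k)\sup|H|$. If $|H|$ is bounded by a product of at most three factors $\|X_i\|$, it changes $\mathbb EH$ by at most $2\theta(k)$.

To see the second claim, note that the positive and negative parts of the difference of the two laws each have mass at most $\beta(k)$, and each is dominated by one of the laws. Under either law, every factor has quantile function $Q$. Now bound the product by the average of the terms $(1+\|X_i\|)^3$. The argument also allows factors taken from an independent copy of the sequence.

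In particular, the entries of $\Sigma_l:=\mathbb E[X_0\otimes X_l]$ are at most $2\theta(l)$ in absolute value, and those of $\Sigma$ are at most $4\nu$.

**Lemma A.3.** *For $j\ge1$ and smooth $g$ with bounded derivatives,*
$$
|(P_j-\Gamma_j)g|_0\le C\nu\big(|g|_2+j|g|_3+j\nu|g|_4\big). \tag{4}
$$
*Moreover,*
$$
\mathbb E\|S_j\|^2\le C\nu\ell j,\qquad \mathbb E\max_{i\le j}\|S_i\|^2\le C\nu\ell j\log^2(ej). \tag{5}
$$

*Proof.* Fix $j\ge0$, and let $T_l=S_{(l,j]}$. We have
$$
\nabla g(T_{l-1})-\nabla g(T_l)=\nabla^2g(T_l)X_l+\varrho_l,
$$
where $\varrho_l$ depends on $(X_i)_{i\ge l}$ and $\|\varrho_l\|_1\le|g|_3\|X_l\|^2$. Since $X_0$ is centered, decoupling gives $|\mathbb E\langle X_0,\varrho_l\rangle|\le2|g|_3\theta(l)$. Taylor's formula and telescoping yield
$$
\mathbb Eg(X_0+T_0)-\mathbb Eg(T_0)=\tfrac12\kappa_0+\sum_{l=1}^j\kappa_l+O(\nu|g|_3),\qquad \kappa_l:=\mathbb E\langle X_0\otimes X_l,\nabla^2g(T_l)\rangle .
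$$

Let $G_m=\nabla^2g(T_{m-1})-\nabla^2g(T_m)$, so that $\|G_m\|_1\le|g|_3\|X_m\|$. Let $G_m'$ be the same quantity for an independent copy of the sequence. Then
$$
\kappa_l-\langle\Sigma_l,\mathbb E\nabla^2g(T_0)\rangle=\sum_{l<m\le j}\mathbb E\langle X_0\otimes X_l,G_m\rangle-\sum_{1\le m\le j}\mathbb E\langle X_0\otimes X_l,G'_m\rangle .
$$
Each term with $m\le2l$ is at most $2|g|_3\theta(l)$ in absolute value, by decoupling $X_0$. For $m>2l$, the two terms with index $m$ differ by at most $2|g|_3\theta(m-l)$. The sum of these bounds over $l$ and $m$ is $O(\nu|g|_3)$.

Write $\mathcal L=\frac12\langle\Sigma,\nabla^2\rangle$. Applying the above to all translates of $g$ gives
$$
|(P_{j+1}-P_j-\mathcal LP_j)g|_0\le C\nu|g|_3+C|g|_2\sum_{l>j}\theta(l).
$$
The heat equation gives $|(\Gamma_1-I-\mathcal L)g|_0\le C\nu^2|g|_4$. Now (4) follows from $P_j-\Gamma_j=\sum_{i<j}\Gamma_{j-1-i}(P_{i+1}-\Gamma_1P_i)$.

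For (5), let $G(x)$ be the square of the $\ell^q$ norm with $q=2\log(ep)$. Then $\|x\|^2\le G(x)\le e\|x\|^2$. By the 2-smoothness of this norm (Pinelis, 1994),
$$
|\langle y,\nabla G(x+z)-\nabla G(x)\rangle|\le C\ell\|y\|\|z\|.
$$
Telescoping $\nabla G(T_0)$ and decoupling $X_0$ give $\mathbb EG(X_0+T_0)-\mathbb EG(T_0)\le C\ell\sum_l\theta(l)$. This proves the first bound. The second follows from the Rademacher–Menshov decomposition into dyadic blocks. ∎

The next lemma replaces one block by a Gaussian vector. Its main term involves the derivatives of $P_{j'}g$, which will be much smaller than those of $g$.

**Lemma A.4.** *If $j\ge2rK$, then*
$$
\begin{aligned}
|(P_j-\Gamma_KP_{j-K})g|_0\le{}& C\nu\max_{j-2rK\le j'\le j}\big(|P_{j'}g|_2+K|P_{j'}g|_3+K\nu|P_{j'}g|_4\big)\\
&+C\beta(K)|g|_0+C(\nu\ell K)^{r/2}|g|_r .
\end{aligned}
$$
*If $j<2rK$, the first term with $j'=0$ bounds $|(P_j-\Gamma_j)g|_0$.*

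*Proof.* The second assertion is (4). For the first, let $B_i=S_{((i-1)K,iK]}$. For $J\subset\{2,4,\dots,2r\}$, put
$$
U_J=S_j-\sum_{i\in J}B_i,\qquad e_J=\mathbb E\big[g(x+U_J)-\Gamma_Kg(x+U_J-B_1)\big].
$$
We must bound $e_\emptyset$.

The sum $\sum_J(-1)^{|J|}e_J$ is the expected difference of two $r$-fold finite differences with increments $B_2,B_4,\dots,B_{2r}$. Each of these is bounded by
$$
\min\Big\{2^r|g|_0,\ |g|_r\prod_{i=1}^r\|B_{2i}\|\Big\}.
$$
Decoupling the blocks and using (5) bounds the sum by the last two terms in the statement.

Now let $J\ne\emptyset$ have minimum $i_0$ and maximum $i_1$, and put $k=(i_0-1)K$. Decoupling across the deleted blocks $i_0$ and $i_1$ gives
$$
e_J=(P_k-\Gamma_KP_{k-K})\,\Pi\,P_{j-i_1K}\,g(x)+O(\beta(K)|g|_0).
$$
Since $P_k-\Gamma_KP_{k-K}=(P_k-\Gamma_k)-\Gamma_K(P_{k-K}-\Gamma_{k-K})$, the bound (4) finishes the proof. ∎

We now prove Lemma A.1. Let $\Lambda_m$ be the least nonnegative number such that
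$$
|P_jf_{R,s}|_m\le(c_m+1)\Big(\frac\ell{j+s^2}\Big)^{m/2}+\Lambda_ms^{-m} \tag{6}
$$
for all $R$, $j\ge0$ and $s\ge s_*$ with $j+s^2\le2n$. Lemma 4.1 gives $\Lambda_m\le c_m\ell^{m/2}$.

Fix such $R,j,s$, fix $0\le m\le40$, and put $N=j+s^2$. Starting from $j_0=j$, define
$$
s_i^2=N-j_i,\qquad K_i=\lceil s_i^2n^{-\gamma}\rceil,\qquad j_{i+1}=j_i-K_i,
$$
and stop at the first index $I$ with $j_I<2rK_I$. The numbers $s_i^2$ grow by a factor of at least $1+n^{-\gamma}$ at each step. Hence
$$
I+1\le Cn^\gamma\log n,\qquad K_i\le2s_i^2n^{-\gamma},\qquad\sum_{i\le I}K_i\le2N.
$$
Also $N/2\le j'+s_i^2\le N$ whenever $j_i-2rK_i\le j'\le j_i$. By telescoping and (2),
$$
(P_j-\Gamma_j)f_{R,s}=\sum_{i<I}\Pi\,(P_{j_i}-\Gamma_{K_i}P_{j_i-K_i})f_{R,s_i}+\Pi\,(P_{j_I}-\Gamma_{j_I})f_{R,s_I}.
$$

To bound the seminorm $|\cdot|_m$ of each term, apply Lemma A.4 to $g=\langle T,\nabla^mf_{R,s_i}\rangle$, where $T$ is any tensor with entries in $[-1,1]$. Then insert (6) for the orders $m+2$, $m+3$ and $m+4$. There are three contributions.

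- The first term of (6) contributes at most
$$
C(\ell/N)^{m/2}\Big[\frac{\nu(I+1)\ell}N+\frac{\nu\ell^{3/2}}{\sqrt N}+\frac{\nu^2\ell^2}N\Big]\le C(\ell/N)^{m/2}\frac{\nu\ell^{3/2}}{\sqrt N}.
$$
- Write $\bar\Lambda_m=\max\{\Lambda_{m+2},\Lambda_{m+3},\Lambda_{m+4}\}$. The second term of (6) contributes at most
$$
Cs^{-m}\bar\Lambda_m\,\nu^2(I+1)n^{-\gamma}/s_*\le s^{-m}n^{-1/10}\bar\Lambda_m.
$$
- By (1) and Lemma 4.1, the last two terms of Lemma A.4 contribute at most
$$
Cs^{-m}(I+1)\ell^{20}\big[n^{-1/2-16\gamma}+(\nu\ell^2n^{-\gamma})^{r/2}\big]\le s^{-m}n^{-1/2}.
$$

Therefore
$$
|(P_j-\Gamma_j)f_{R,s}|_m\le C\frac{\nu\ell^{3/2}}{\sqrt N}\Big(\frac\ell N\Big)^{m/2}+s^{-m}\big(n^{-1/10}\bar\Lambda_m+n^{-1/2}\big). \tag{7}
$$
Here $C\nu\ell^{3/2}/\sqrt N\le1$ for large $n$, and $|\Gamma_jf_{R,s}|_m\le c_m(\ell/N)^{m/2}$ by (2). Hence
$$
\Lambda_m\le n^{-1/10}\bar\Lambda_m+n^{-1/2}\qquad(m\le40).
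$$
Ten iterations give $\Lambda_m\le Cn^{-1}\ell^{22}+2n^{-1/2}\le3n^{-1/2}$ for $m\le4$. Taking $m=0$ and $s=s_*$ in (7) proves Lemma A.1. ∎

### A.5. Proof of Lemma A.2

Throughout this section, $s=s_*$ and $w=sn^c$. For large $n$ we have $\mathbb P[s\|Z\|>w]\le1/n$.

We first derive anti-concentration bounds at the faces and at the corners of a hyper-rectangle.

**Lemma A.5.** *For every hyper-rectangle, $n/2\le j\le n$, $x\in\mathbb R^p$ and $0\le y\le z$,*
$$
\mathbb P\big[|d_{(1)}(S_j+x)|\le y\big]\le C\Delta+C(y+w)\sqrt{\ell/n}, \tag{8}
$$
$$
\mathbb P\big[|d_{(1)}(S_j+x)|\le y,\ d_{(2)}(S_j+x)\ge-z\big]\le C\Delta+C(y+w)(z+w)\,\ell/n. \tag{9}
$$

*Proof.* Translating the hyper-rectangle, we may take $x=0$. For $J\subset\{1,\dots,p\}$, the function $d_J=\max_{k\in J}d_k$ is 1-Lipschitz, and its sublevel sets are hyper-rectangles. Outside an event of probability $1/n$, adding $sZ$ changes every $d_J$ by at most $w$. Lemmas A.1 and 4.1 now give (8).

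For (9), choose $J$ uniformly at random. With probability $1/4$, the coordinate attaining $d_{(1)}$ lies in $J$ and the one attaining $d_{(2)}$ does not. The left side is therefore at most
$$
\frac4n+4\max_J\mathbb P\big[|d_J(S_j+sZ)|\le y+w,\ |d_{J^c}(S_j+sZ)|\le z+w\big].
$$
This probability is a signed sum of four hyper-rectangle probabilities. By Lemma A.1, replacing $S_j$ by $Y_j$ costs $C\Delta$. Write $Y_j+sZ$ as $Y'+\sqrt jZ'$, where $Z'$ is standard Gaussian and independent of $Y'$. Given $Y'$, the two events are independent, and Lemma 4.1 applies to each. ∎

The next lemma expresses the smoothness of the one-dimensional occupation measures.

**Lemma A.6.** *Fix a coordinate $k$, and let $\phi_j(t)=\mathbb E\exp(\mathrm itS_j^{(k)})$. There is $c_0=c_0(a,b)\in(0,1]$ such that, for $0<|t|\le c_0/\nu$ and $A\ge1$,*
$$
\rho_A(t):=A^{-2}\sum_{h,h'=1}^A|\phi_{|h-h'|}(t)|^2\le CA^{\gamma-1}t^{-2}.
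$$

*Proof.* Let $\tilde S_j$ be the difference of two independent copies of $S_j^{(k)}$. The pair of sequences has mixing coefficients at most $2\beta$. Put
$$
F_A=\sum_{h=1}^Ae^{\mathrm it\tilde S_h},\qquad x_A=\mathbb E|F_A|^2=A^2\rho_A(t),\qquad y_A=(\mathbb E|F_A|^4)^{1/2}.
$$
Then $x_A\ge A$, and $x_A$ is nondecreasing in $A$. Let $L$ be a large integer, to be chosen below.

*Loss of phase.* Let $\omega_A=\sup|\mathbb E[Ue^{\mathrm it\tilde S_A}V]|$. The supremum is over complex $U,V$ bounded by $1$, where $U$ depends on times $\le0$ and $V$ on times $>A$. This quantity is nonincreasing in $A$. Deleting $j_1$ summands at each end and decoupling gives
$$
\omega_{j+2j_1}\le|\phi_j(t)|^2+C\beta(j_1)+Cj_1\nu|t|.
$$
For $j=\lceil M_0/t^2\rceil$, $M_0\ge1$ and $\nu|t|\le1$, the bound (4) gives $|\phi_j(t)|\le e^{-M_0/2}+CM_0\nu|t|$. Choose $M_0$ and $j_1$ large, and then $c_0$ small, depending on $L$. We obtain $\omega_A\le L^{-4}$ for all $A\ge A_0:=j+2j_1$, where $A_0\le C(L)/t^2$.

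Now truncate general $U$ and $V$ at $L$ times their $L^4$ norms. Hölder's inequality gives
$$
|\mathbb E[Ue^{\mathrm it\tilde S_A}V]|\le3L^{-2}\|U\|_4\|V\|_4\qquad(A\ge A_0). \tag{10}
$$

*Recursion.* For $A\ge A_0$, write $F_{LA}=\sum_{i=0}^{L-1}e^{\mathrm it\tilde S_{iA}}F^{(i)}$, where $F^{(i)}$ is the copy of $F_A$ built from the times $(iA,(i+1)A]$. In the second moment, bound diagonal and adjacent terms by $x_A$, and all others by (10). This gives
$$
x_{LA}\le3Lx_A+3y_A .
$$

For the fourth moment, use $|F_{LA}|\le\sum_i|F^{(i)}|$, and treat even and odd $i$ separately. Decoupling changes each term in the expanded fourth power by at most $CA^4\beta(A)\le CA^2\le Cx_A^2$. Since $\mathbb E|F_A|^3\le x_A^{1/2}y_A$, we get
$$
y_{LA}^2\le C\big(Ly_A^2+L^2x_Ay_A+L^4x_A^2\big),
$$
and hence $y_{LA}\le C(L^{1/2}y_A+L^2x_A)$.

Thus $z_A:=x_A+y_A/L$ satisfies $z_{LA}\le C_1Lz_A$, with $C_1$ independent of $L$. Choose $L$ so that $C_1\le L^\gamma$. Iterating from $z_{A_0}\le2A_0^2$ and using monotonicity gives $x_A\le CA_0^2(A/A_0)^{1+\gamma}$ for $A\ge A_0$. So $\rho_A(t)\le C(A_0/A)^{1-\gamma}$, and this is trivial for $A<A_0$. The claim follows because $|t|\le1$. ∎

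We now prove Lemma A.2, with $c_0$ from Lemma A.6 and $R=\prod_k[u_k,v_k]$. Put
$$
H=g_R-f_{R,s},\qquad \psi(y)=\mathbb P[y+\zeta/t_0\le0]-\mathbb P[y+sZ^{(1)}\le0].
$$
We have $|H|\le1$. Since $st_0\ge n^{0.1}$ for large $n$, also $\mathbb P[|\zeta|/t_0>w]\le1/n$. Consequently:

- **(H1)** $|H(x)|\le1/n$ if $|d_{(1)}(x)|>w$, and $|\psi(y)|\le1/n$ if $|y|\ge w$.
- **(H2)** If $d_l(x)<-w$ for all $l\ne k$, then $H(x)=\psi(x^{(k)}-v_k)-\psi(x^{(k)}-u_k)+O(1/n)$.

**Step 1: shifting and decoupling.** Let $A=\lfloor n^{3/4}\rfloor$ and $K=\lceil s^2n^{-\gamma}\rceil$. By stationarity,
$$
\mathbb EH(S_n)=\mathbb E\Big[\frac1A\sum_{h=1}^AH(S_{(h,h+n]})\Big].
$$
Inside $(A,A+2rK]$, fix $r$ blocks of length $K$ separated by gaps of length $K$. Do the same inside $(n-2rK,n]$. Call a block *small* if its sum has norm at most $s$.

By (5), a given block fails to be small with probability at most $Cn^{c-\gamma}$. By decoupling and (1), both families contain a small block, except with probability $O(n^{-1/2})$.

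For a pair of blocks, one from each family, write
$$
S_{(h,h+n]}=M+\xi+W_h.
$$
Here $\xi$ is the sum over the two blocks, $M$ is the sum over the times between them, and $W_h$ is the sum over the two remaining outer intervals. Define
$$
\Theta=\sup_{\|\xi'\|\le2s}\Big|\frac1A\sum_{h=1}^AH(M+\xi'+W_h)\Big|\le1 .
$$
Then $|\mathbb EH(S_n)|$ is at most $Cn^{-1/2}$ plus the sum of $\mathbb E\Theta$ over the $r^2$ pairs.

Fix one pair. Since $\Theta$ does not depend on the observations in the two blocks, we may decouple across both, at a cost of $O(n^{-1/2})$. From now on the left part, the middle part and the right part are independent. The vector $M$ is distributed as $S_j$ for some $j\in[n/2,n]$.

Let $D$ be the smallest number of the form $2^is$, $i\ge0$, that is at least $\max_h\|W_h\|+2s+w$. It is independent of $M$, and (5) gives
$$
(\mathbb ED^2)^{1/2}\le Cn^{3/8+c}. \tag{11}
$$

**Step 2: corners.** On the event $\{d_{(2)}(M)\ge-D\}$, (H1) gives
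$$
\Theta\le\frac1n+\frac1A\sum_h1\big\{|d_{(1)}(M+W_h)|\le w+2s,\ d_{(2)}(M+W_h)\ge-2D\big\}.
$$
Apply (9) conditionally on $(W_h)_h$. By (11), this event contributes to $\mathbb E\Theta$ at most
$$
C\Delta+Cw\,\mathbb ED\,\ell/n\le C\Delta+Cn^{-1/2-\gamma+3c}\le C\Delta.
$$

**Step 3: faces.** On the event $\{d_{(2)}(M)<-D\}$, let $k$ be the coordinate attaining $d_{(1)}(M)$. Then (H2) applies to every $M+\xi'+W_h$. With
$$
\Psi_k(y)=\frac1A\sum_{h=1}^A\psi(y+W_h^{(k)}),
$$
we obtain
$$
\Theta\le\frac Cn+\sup_{|y|\le2s}|\Psi_k(M^{(k)}-v_k+y)|+\sup_{|y|\le2s}|\Psi_k(M^{(k)}-u_k+y)|.
$$
We treat the term with $v_k$. The other follows by reflection.

For integers $m$ and $d\in\{2^is:i\ge0\}$, put
$$
\Psi^*_{k,m}=\sup\{|\Psi_k(y)|:(m-2)s\le y\le(m+3)s\},
$$
$$
E_{k,m}(d)=\big\{M^{(k)}-v_k\in(ms,(m+1)s],\ \ M^{(l)}-v_l\le-d\ \text{ for all }l\ne k\big\}.
$$
By (H1), the term with $v_k$ is at most $1/n$ unless $M^{(k)}-v_k\in(-D,D]$. It is therefore at most $1/n+\Theta'$, where
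$$
\Theta'=\sum_{k=1}^p\ \sum_{-D/s\le m<D/s}\Psi^*_{k,m}\,1_{E_{k,m}(D)} .
$$

Let $\lambda_k(d)=\max_{-d/s\le m<d/s}\mathbb P[E_{k,m}(d)]$, attained at $m=m_k$. The events $E_{k,m_k}(d)$, $1\le k\le p$, are disjoint. On each of them, $\max_l(M^{(l)}-v_l-m_ls)\in(0,s]$. So they all lie near the boundary of a single orthant, and (8) gives
$$
\sum_k\lambda_k(d)\le C\Delta+Cw\sqrt{\ell/n}\le Cn^{-3/8-\gamma+2c}. \tag{12}
$$

Put $\mathcal V=\max_k\mathbb E\sum_{m\in\mathbb Z}(\Psi_{k,m}^*)^2$. Since $M$ is independent of $(W_h)_h$, the Cauchy–Schwarz inequality gives
$$
\mathbb E\Theta'\le\sum_d\sum_k\lambda_k(d)\Big(\frac{2d}s\,\mathbb P[D=d]\Big)^{1/2}\mathcal V^{1/2}
\le Cn^{-3/8-\gamma+2c}\,s^{-1/2}(\mathbb ED^2)^{1/4}\,\mathcal V^{1/2}. \tag{13}
$$
In the last step we used (12), and summed $\mathbb P[D=d]\le\min\{1,\mathbb ED^2/d^2\}$ over the dyadic values of $d$.

**Step 4: the Fourier estimate.** The Sobolev inequality on intervals of length $5s$ gives
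$$
\sum_m(\Psi^*_{k,m})^2\le C\int\big(s^{-1}|\Psi_k|^2+s|\Psi_k'|^2\big)\,dy.
$$
For $h<h'$, the difference $W_h-W_{h'}$ is the difference of two independent copies of $S_{h'-h}$. Hence $\mathbb E|A^{-1}\sum_h\exp(\mathrm itW_h^{(k)})|^2=\rho_A(t)$. By Plancherel's identity,
$$
\mathbb E\sum_m(\Psi^*_{k,m})^2\le C\int(s^{-1}+st^2)\,|\hat\psi(t)|^2\rho_A(t)\,dt,
$$
where
$$
|\hat\psi(t)|=\frac{|\chi(t/t_0)-e^{-s^2t^2/2}|}{|t|}\le C\min\{s^2|t|,\ |t|^{-1}\}.
$$
On $|t|\le t_0$, Lemma A.6 bounds the integral by $Cs^2A^{\gamma-1}$. On $|t|>t_0$, the term $\chi(t/t_0)$ vanishes and $\rho_A\le1$, so the integral is at most $Ce^{-s^2t_0^2}\le C/n$. Thus $\mathcal V\le Cs^2A^{\gamma-1}$.

Substituting this bound and (11) into (13) gives
$$
\mathbb E\Theta'\le Cn^{-1/2-9\gamma/8+5c/2}\le Cn^{-1/2}.
$$
Together with Steps 1 and 2, this yields $|\mathbb EH(S_n)|\le C\Delta$, which proves Lemma A.2. ∎
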